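\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathbf g}
\newcommand{\dto}{\rightrightarrows}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{A counterexample to the strong positivity conjecture for cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strong positivity conjecture of Fomin and Zelevinsky says that every cluster algebra has a basis that contains the cluster monomials and has nonnegative structure constants.
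We show that the conjecture is false.
For each $n\ge7$ we give a connected quiver on $n$ vertices whose cluster algebra has no such basis, for any choice of geometric coefficients and for any quantization.
In particular, these cluster algebras have no monoidal categorification.
The proof uses $\g$-vectors to find all cluster variables of degree zero in a certain grading.
A relation among these variables would force a positive basis to contain an element that is not in the cluster algebra.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{intro sec}
Fomin and Zelevinsky defined cluster algebras~\cite{ca1} in order to understand dual canonical bases and their positivity properties.
They expected every cluster algebra to carry a basis of the same kind.
This expectation is made precise by the \newword{strong positivity conjecture} (see~\cite{Fomin}).
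It asserts that every cluster algebra has a \newword{positive basis}, meaning a basis that contains the cluster monomials and has nonnegative structure constants.

Two consequences of the conjecture are now theorems: the cluster monomials are linearly independent, and cluster variables have positive Laurent expansions~\cite{GHKK,LS}.
Positive bases have been built for many classes of cluster algebras by means of monoidal categorification.
Gross, Hacking, Keel and Kontsevich~\cite{GHKK} constructed a positive basis of theta functions in great generality.
However, the theta functions span an algebra that can be larger than the cluster algebra, so their work does not decide the conjecture.
Section~\ref{conj sec} reviews the known cases.

In this paper, we disprove the conjecture.
For $n\ge7$, set $m=n-6$ and let $Q_n$ be the quiver with vertices $p,q,s_1,\ldots,s_m,k_1,k_2,x_1,x_2$ and arrows
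\begin{equation}\label{the quiver}
p\dto q,\qquad q\dto s_j\dto p,\qquad q\to k_i\to p,\qquad k_i\dto x_i
\end{equation}
for $j=1,\ldots,m$ and $i=1,2$.
With the vertices in this order, the exchange matrix of $Q_7$ is
\[
\left[\begin{array}{rrrrrrr}
0&2&-2&-1&-1&0&0\\
-2&0&2&1&1&0&0\\
2&-2&0&0&0&0&0\\
1&-1&0&0&0&2&0\\
1&-1&0&0&0&0&2\\
0&0&0&-2&0&0&0\\
0&0&0&0&-2&0&0
\end{array}\right].
\]
The following theorem summarizes our results.
More precise statements are Theorems~\ref{no basis} and~\ref{no quantum basis}.

\begin{theorem}\label{main}
Let $n\ge7$ and let $\A$ be a cluster algebra of geometric type whose mutable quiver is $Q_n$.
The frozen variables, if there are any, may be inverted or not.
Then $\A$ has no positive basis, even after extending scalars to $\RR$.
No quantum cluster algebra with mutable quiver $Q_n$ has a positive basis.
\end{theorem}

Hernandez and Leclerc~\cite{HL} introduced monoidal categorifications of cluster algebras.
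In such a categorification, the classes of simple objects form a positive basis.
Thus we have the following corollary.

\begin{cor}\label{no categorification}
The cluster algebras in Theorem~\ref{main} have no monoidal categorification.
\end{cor}

If frozen variables are not inverted, then the conjecture fails even for a locally acyclic quiver in the sense of Muller~\cite{Muller1}.

\begin{cor}\label{loc acyclic}
There is a cluster algebra of rank $6$, with one frozen variable that is not inverted, whose mutable quiver is locally acyclic and which has no positive basis.
\end{cor}

The proof turns on one Laurent polynomial.
Name each initial cluster variable after its vertex, and set
\begin{equation}\label{z def}
r=k_1k_2\,s_1^2\cdots s_m^2,\qquad z=\frac{p^2+q^2+r}{pq}.
\end{equation}
The elements $z(1+k_1^2)^2$ and $z(1+k_2^2)^2$ are both in the coefficient-free cluster algebra.
The obvious relation between them becomes an equality of two sums of products of cluster variables.
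In a positive basis, the two sums have the same expansion.
Comparing Laurent monomials then shows that some basis element is a multiple of $z$.

The main work is to show that $z$ is not in the cluster algebra.
For this, we follow the point of view of Reading and Speyer's frameworks~\cite{framework}, in which an explicit model describes part of the exchange graph together with its $\g$-vectors.
Our model consists of certain \newword{standard seeds}.
We use $\g$-vectors to show that these seeds account for every cluster variable of degree zero, in a grading where no cluster variable has negative degree.
We then find a curve along which $z$ varies while all of these variables are constant.

We close the introduction with two remarks.
The first concerns the sources of the ingredients.
The element $z$ comes from Sherman and Zelevinsky's work on the Kronecker quiver~\cite{SZ}.
Gradings were used to show that an element is missing from a cluster algebra in~\cite{ca3}, for the Markov quiver.
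That argument does not apply directly to $z$, which has degree zero.
The three-term relation in Lemma~\ref{three step} is a generalized exchange relation in the sense of~\cite{CS}, of the kind that Reading and Stella find in affine type~\cite{RStella}.
Our curve lies in the fixed locus of a group of rescalings of the cluster variables, and such fixed loci are studied in~\cite{CGSS}.
The effect of not inverting frozen variables is studied in~\cite{BMS}.

The second remark concerns what is not proved.
Theorem~\ref{main} is about the cluster algebra itself, and it says nothing against positive bases for upper cluster algebras.
The quiver $Q_n$ contains the Markov quiver, so it has no green-to-red sequence~\cite{Muller2}.
We do not know whether there is a counterexample that has a green-to-red sequence and inverted frozen variables, and we do not claim that $7$ is the smallest possible rank.

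\section{Cluster algebras and positive bases}\label{background sec}
In this section, we fix conventions, quote the results that we need, and state the conjecture.

\subsection{Cluster algebras}\label{ca sec}
A \newword{quiver} has no loops or oriented $2$-cycles.
Its exchange matrix has entries $b_{ij}$ equal to the number of arrows $i\to j$ minus the number of arrows $j\to i$.
To \newword{mutate} at $k$, one adds an arrow $i\to j$ for each path $i\to k\to j$, reverses the arrows at $k$, and cancels $2$-cycles.
We write $[a]_+$ for $\max(a,0)$.

A \newword{seed} is a quiver with an indeterminate at each vertex, and we use the same symbol for a vertex and its variable.
Mutation at $k$ replaces the variable $k$ by the variable $k'$ given by
\[kk'=\prod_{i\to k}i+\prod_{k\to j}j,\]
with one factor for each arrow.
Some vertices may be \newword{frozen}, meaning that they are never mutated.
The variables at the other vertices, in all seeds obtained by mutation, are the \newword{cluster variables}.
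The \newword{cluster algebra of geometric type} is the ring generated by the cluster variables and the frozen variables.
Depending on the convention, one also adjoins the inverses of the frozen variables.
The algebra is \newword{coefficient-free} if there are no frozen vertices.
A \newword{cluster monomial} is a monomial in the variables of a single seed, frozen variables included.

Every element of the cluster algebra is a Laurent polynomial in the variables of any one seed~\cite{ca1}.
Setting the frozen variables equal to $1$ sends each cluster variable to the corresponding cluster variable of the coefficient-free algebra.
We call this map \newword{specialization}.

\subsection{$\g$-vectors}\label{g sec}
In this subsection there are no frozen vertices.
Fix an occurrence $X$ of a cluster variable in some seed.
With respect to each seed $t$, it has a \newword{$\g$-vector} $\g=(g_i)$, and
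\begin{equation}\label{separation}
X=F(\hat y)\prod_i i^{\,g_i},\qquad\text{where }\hat y_j=\prod_i i^{\,b_{ij}}.
\end{equation}
Here $i$ runs over the variables of $t$, and $F$ is a polynomial~\cite[Corollary~6.3]{ca4}.
The $\g$-vector of a cluster monomial is the corresponding sum of $\g$-vectors.

It is convenient to record $\g$ by adding a vertex $\star$ to the quiver of $t$, with $b_{i\star}=g_i$.
The following theorem restates parts of \cite[Theorem~1.7]{QP2}.
See \cite[Section~3.3]{framework} for the circle of conjectures to which it belongs.

\begin{theorem}\label{g rules}
Let $X$ be a cluster variable and let $t$ be a seed.
\begin{enumerate}
\item \label{g mutates}
When $t$ is mutated at $k$, the $\g$-vector of $X$ changes by mutating the enlarged quiver at $k$.
\item \label{g determines}
Cluster monomials with the same $\g$-vector are equal.
In particular, if the $\g$-vector of $X$ with respect to $t$ is nonnegative, then $X$ is the monomial $\prod_i i^{\,g_i}$ in the variables of $t$.
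\end{enumerate}
\end{theorem}

The next theorem is a consequence of the ``enough $\g$-pairs'' theorem of Cao and Li~\cite{CL}, which rests on results of~\cite{GHKK,Muller2}.

\begin{theorem}\label{restriction}
Let $\g$ be the $\g$-vector of a cluster variable with respect to a seed $t$, and let $J$ be a set of vertices of $t$.
Then $(g_i)_{i\in J}$ is the $\g$-vector of a cluster monomial for the full subquiver on $J$.
\end{theorem}

Finally, we need one fact about quivers with potentials~\cite{QP1}.
Suppose a quiver has a nondegenerate potential whose Jacobian algebra is finite-dimensional.
Let $P_i$ be the indecomposable projective modules, with the convention that $\Hom(P_i,P_j)$ is spanned by the paths from $i$ to $j$.
(Thus the variable obtained by mutating at $k$ corresponds to the map $P_k\to\bigoplus_{k\to j}P_j$.)

\begin{theorem}\label{presilting}
Let $\g$ be the $\g$-vector of a cluster monomial, and let $P^\pm=\bigoplus_iP_i^{[\pm g_i]_+}$.
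Then there is a map $f\colon P^-\to P^+$ such that every map $P^-\to P^+$ has the form $\phi f+f\psi$, with $\phi\in\End(P^+)$ and $\psi\in\End(P^-)$.
\end{theorem}

Indeed, $\g$ is the index of a rigid object in the cluster category~\cite{Plamondon}.
Such an object gives a two-term presilting complex whose two terms have no common summand \cite[Theorem~4.7 and Proposition~2.5]{AIR}.
The conclusion of Theorem~\ref{presilting} is the presilting condition.

\subsection{The strong positivity conjecture}\label{conj sec}
A \newword{positive basis} of a cluster algebra is a $\ZZ$-basis that contains the cluster monomials and has nonnegative structure constants.
We use the same term for an $\RR$-basis of the real span of the algebra with these two properties.

\begin{conj}\label{strong positivity}
Every cluster algebra has a positive basis.
\end{conj}

Sometimes one asks instead for a basis over the ring of polynomials or Laurent polynomials in the frozen variables, with structure constants that have nonnegative coefficients.
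Multiplying such a basis by all frozen monomials gives a positive basis in our sense, so Theorem~\ref{main} covers this version too.
For a quantum cluster algebra~\cite{BZ} over $\ZZ[v^{\pm1}]$, a positive basis is a $\ZZ[v^{\pm1}]$-basis that contains the quantum cluster monomials and has structure constants in $\ZZ_{\ge0}[v^{\pm1}]$.

The following table lists some of the cases in which positive bases are known, with the coefficients used in the cited papers.

\begin{center}
\begin{tabular}{|l|l|}\hline
Rank $2$, finite and affine type&\cite{SZ}\\\hline
Acyclic quivers&\cite{KQ}\\\hline
Unipotent cells of symmetric Kac--Moody type&\cite{KKKO}\\\hline
Braid varieties&\cite{Bi}\\\hline
Cluster algebras that are spanned by theta functions&\cite{GHKK}, and \cite{DM} for\\
&quantizations of quivers\\\hline
\end{tabular}
\end{center}

General constructions tend to produce bases of algebras that contain the cluster algebra, and the problem of descending to the cluster algebra is then left over.
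See~\cite{Liu} for a recent instance.
Theorem~\ref{main} shows that this obstacle is real, and that no other choice of basis avoids it.

\section{Standard seeds}\label{standard sec}
In this section and the next, $A$ is the coefficient-free cluster algebra of $Q_n$.
We describe a family of seeds that all have essentially the same quiver.
The family comes from a sequence of three mutations, which we analyze in a slightly more general setting so that we can later include the vertex $\star$.

Consider a seed with vertices $p,q,k$, such that the arrows among them are $p\dto q$ and $q\to k\to p$.
Suppose that each other vertex is of one of the following two kinds.
An \newword{inner} vertex $f$ is not adjacent to $k$, and its arrows to and from $\{p,q\}$ are $\mu_f$ arrows $q\to f$ and $\mu_f$ arrows $f\to p$.
An \newword{outer} vertex is adjacent to neither $p$ nor $q$.
Set
\[r=k\prod_{f\text{ inner}}f^{\mu_f},\qquad z=\frac{p^2+q^2+r}{pq},\qquad U=\prod_{a\to k}a,\qquad V=\prod_{k\to c}c,\]
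where the last two products are over the arrows between $k$ and outer vertices.

\begin{lemma}\label{three step}
Mutate at $k$, then at $p$, and then at $q$.
Call the three new variables $\bar p$, $\bar q$ and $\bar k$, in the order in which they are produced.
\begin{enumerate}
\item \label{three quiver}
The new seed has the same form as the old, with $\bar p,\bar q,\bar k$ in the roles of $p,q,k$ and with the same numbers $\mu_f$.
The arrows between $k$ and the outer vertices are reversed.
For each path $a\to k\to c$ with $a$ and $c$ outer, two arrows $a\to c$ are added, and $2$-cycles are cancelled.
No other arrows change.
\item \label{three variables}
We have $k\bar k=U^2+zUV+V^2$.
The element $z$ defined by the new seed equals the element $z$ defined by the old seed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ stand for the inner vertices, and let $a$ and $c$ stand for the outer vertices with $a\to k\to c$, all with their multiplicities.
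The arrows involved are as follows, where $a\to c$ lists only the added arrows.
\[\begin{array}{ll}
\text{After mutating }k\text{:}&p\to q,\quad p\to\bar p\to q,\quad q\to f\to p,\\
&a\to p,\quad q\to c,\quad c\to\bar p\to a,\quad a\to c.\\[3pt]
\text{After mutating }p\text{:}&q\to\bar q,\quad \bar p\to\bar q,\quad \bar p\to q,\quad \bar q\to f\to\bar p,\\
&\bar q\to a\to q,\quad q\to c\to\bar p,\quad a\to c.\\[3pt]
\text{After mutating }q\text{:}&\bar p\dto\bar q,\quad \bar q\to\bar k\to\bar p,\quad \bar q\to f\to\bar p,\\
&c\to\bar k\to a,\quad a\dto c.
\end{array}\]
This proves~\eqref{three quiver}.

The three exchange relations are
\[k\bar p=qU+pV,\qquad p\bar q=\frac rk\,U+q\bar p,\qquad q\bar k=\bar pU+\bar qV.\]
Since $(q^2+r)/p=zq-p$, the first two give $k\bar q=(zq-p)U+qV$.
The third then gives $k\bar k=U^2+zUV+V^2$.

Consider the quadratic form $\Phi(\xi,\eta)=z\xi\eta-\xi^2-\eta^2$, so that $\Phi(p,q)=r$.
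The map $\tau(\xi,\eta)=(\eta,z\eta-\xi)$ preserves $\Phi$ and satisfies $\tau+\tau^{-1}=z$.
Thus $V+U\tau$ multiplies $\Phi$ by $V^2+zUV+U^2=k\bar k$.
We showed above that $(k\bar p,k\bar q)=(V+U\tau)(p,q)$.
Therefore $\Phi(\bar p,\bar q)=r\bar k/k$, which is the monomial $r$ of the new seed.
This says that $z$ is unchanged.
\end{proof}

Lemma~\ref{three step} applies to $Q_n$ with $k=k_i$.
The inner vertices are the $s_j$ and the other vertex $k_{3-i}$, and the outer vertices are $x_1$ and $x_2$.
The elements $r$ and $z$ are those of~\eqref{z def}.
We call the three mutations of the lemma the \newword{$k_i$-move}, and after the move we rename $\bar p,\bar q,\bar k$ as $p,q,k_i$.
The \newword{$x_i$-move} is the mutation at $x_i$.
Each of these moves reverses the double arrow between $k_i$ and $x_i$ and otherwise preserves the quiver, so the moves can be iterated.
A \newword{standard seed} is a seed obtained from the initial seed by a sequence of moves.

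Define a grading on Laurent polynomials in the initial variables by
\begin{equation}\label{grading}
\deg p=\deg q=m,\qquad\deg s_j=1,\qquad\deg k_i=\deg x_i=0.
\end{equation}
Each $\hat y_j$ has degree zero, so every cluster variable is homogeneous by~\eqref{separation}.
The element $z$ has degree zero.
The following proposition is immediate from Lemma~\ref{three step} and the formulas in its proof.

\begin{prop}\label{standard}
The quiver of each standard seed is $Q_n$, up to reversing the double arrows between $k_i$ and $x_i$.
The degrees of its variables are given by~\eqref{grading}.
Among the variables $k_1,k_2,x_1,x_2$, the $k_i$-move changes only $k_i$ and the $x_i$-move changes only $x_i$.
The new variables $k_i^*$ and $x_i'$ satisfy
\begin{equation}\label{moves}
k_ik_i^*=1+zx_i^2+x_i^4,\qquad x_ix_i'=1+k_i^2,
\end{equation}
where $z$ is the same element for all standard seeds.
\end{prop}

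\section{Cluster variables of degree zero}\label{zero sec}
In this section, we find all cluster variables of degree zero and deduce that $z$ is not in $A$.

\subsection{The classification}\label{class sec}

\begin{theorem}\label{classification}
Every cluster variable of $A$ has nonnegative degree.
Every cluster variable of degree zero is a monomial in the variables $k_1,k_2,x_1,x_2$ of some standard seed.
\end{theorem}

We prepare for the proof with two lemmas.
Let $X$ be a cluster variable and let $\g$ be its $\g$-vector with respect to a standard seed.

\begin{lemma}\label{markov}
We have $\deg X\ge0$.
If $\deg X=0$, then $g_p=g_q=0$ and $g_{s_j}=0$ for all $j$.
\end{lemma}

\begin{proof}
By~\eqref{separation} and Proposition~\ref{standard},
\[\deg X=\sum_{j=1}^m\,(g_p+g_q+g_{s_j}).\]
The full subquiver on $\{p,q,s_j\}$ is the Markov quiver, an oriented triangle of double arrows.
By Theorem~\ref{restriction}, $(g_p,g_q,g_{s_j})$ is the $\g$-vector of a cluster monomial for this quiver.

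Grade the Markov cluster algebra by giving each initial variable degree $1$.
Every exchange relation has the form $aa'=b^2+c^2$, so every cluster variable has degree $1$.
The degree of a cluster monomial is the sum of the entries of its $\g$-vector.
Thus $g_p+g_q+g_{s_j}\ge0$, with equality only if the cluster monomial is $1$.
In that case all three entries are zero.
\end{proof}

Now suppose $\deg X=0$ and fix $i\in\{1,2\}$.
Write $k$ and $x$ for $k_i$ and $x_i$, and set $\alpha=|g_k|$ and $\beta=|g_x|$.
Name the double arrow between $k$ and $x$ as $a\dto c$, so that $\{a,c\}=\{k,x\}$.
We call the standard seed \newword{cyclic} (for $X$ and $i$) if $g_a<0<g_c$.
Equivalently, $a\dto c\to\star\to a$ is an oriented triangle.

\begin{lemma}\label{rigid}
If the seed is cyclic, then $2\alpha^2+\beta^2\ge4\alpha\beta$.
\end{lemma}

\begin{proof}
Consider the full subquiver on $\{p,q,k,x\}$.
Name its arrows $e_1,e_2\colon p\to q$, $u\colon q\to k$ and $w\colon k\to p$, and compose paths from left to right.
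The potential $e_1uw$ has relations $uw=we_1=e_1u=0$.
Up to rotation, every oriented cycle contains $uw$.
Thus the potential is rigid, and hence nondegenerate~\cite{QP1}.
The Jacobian algebra is finite-dimensional.

The nonzero paths from $k$ to itself are the trivial path and $we_2u$.
The vertex $x$ is a source or a sink, joined to $k$ by two arrows.
Therefore
\[\dim\End(P_k)=2,\qquad\dim\End(P_x)=1,\qquad\dim\Hom(P_a,P_c)=4.\]
By Theorem~\ref{restriction} and Lemma~\ref{markov}, the vector $(0,0,g_k,g_x)$ is the $\g$-vector of a cluster monomial for the subquiver.
In Theorem~\ref{presilting}, we have $P^-=P_a^{|g_a|}$ and $P^+=P_c^{g_c}$.
That theorem gives a linear surjection from $\End(P^+)\oplus\End(P^-)$, which has dimension $2\alpha^2+\beta^2$, onto $\Hom(P^-,P^+)$, which has dimension $4\alpha\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
The first assertion is part of Lemma~\ref{markov}.
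Let $X$ have degree zero.
By the same lemma, $\star$ is an outer vertex in every standard seed.
Thus Theorem~\ref{g rules}\eqref{g mutates} and Lemma~\ref{three step}\eqref{three quiver} describe the effect of the moves on $\g$.
The $x$-move reverses the arrows at $x$ and adds one arrow for each path through $x$ in the triangle $\{k,x,\star\}$.
The $k$-move reverses the arrows at $k$ in this triangle and adds two arrows for each path through $k$ in the triangle.
Neither move changes any entry of $\g$ other than $g_k$ and $g_x$.

Starting from any standard seed, apply $k$-moves and $x$-moves so as to minimize $\alpha+\beta$.
Suppose the resulting seed is cyclic.
Then the $k$-move replaces $(\alpha,\beta)$ by $(\alpha,|4\alpha-\beta|)$, and the $x$-move replaces it by $(|2\beta-\alpha|,\beta)$.
Since $\alpha$ and $\beta$ are positive, minimality gives $\beta\le2\alpha$ and $\alpha\le\beta$.
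Thus
\[2\alpha^2+\beta^2-4\alpha\beta=(2\alpha-\beta)^2-2\alpha^2\le-\alpha^2<0,\]
contradicting Lemma~\ref{rigid}.

The seed is therefore not cyclic, so either $g_a$ and $g_c$ are both nonnegative, or $g_c\le0$.
In the latter case, $c$ is a sink of the triangle.
The move at $c$ negates $g_c$, fixes $g_a$, and reverses the double arrow.
If $g_a<0$, then $a$ is now a sink of the triangle, and the move at $a$ negates $g_a$ and fixes $g_c$.
In every case, we reach a standard seed with $g_k\ge0$ and $g_x\ge0$.

Carry out this procedure for $i=1$ and then for $i=2$.
In the final seed, $\g$ is nonnegative and is supported on $\{k_1,k_2,x_1,x_2\}$.
The theorem follows from Theorem~\ref{g rules}\eqref{g determines}.
\end{proof}

\subsection{A missing element}\label{missing sec}
From now on, the letters $p,q,s_j,k_i,x_i$ refer to the initial seed unless we say otherwise.
The elements $z,k_1,k_2,x_1,x_2$ are algebraically independent, because $z$ depends on $p$.
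Let $K$ be the field that they generate over $\CC$.

\begin{theorem}\label{missing}
Every element of degree zero in the complex span $\CC A$ lies in $K$.
The element $z$ is not in $\CC A$.
\end{theorem}

\begin{proof}
By Theorem~\ref{classification}, the degree-zero part of $\CC A$ is generated by the variables $k_i$ and $x_i$ of all standard seeds.
These are in $K$ by~\eqref{moves}.

Let $L=\CC(z,\xi_1,\eta_1,\xi_2,\eta_2)$, where the $\xi_i$ and $\eta_i$ are new indeterminates.
Embed $K$ in $L((t))$ by fixing $z$, sending $x_i$ to $\xi_it$, and sending $k_i$ to a square root of $-1+\xi_i\eta_it^2$ in $L[[t]]$.
This is an embedding because $z$, the $\xi_it$ and the $\xi_i\eta_it^2$ are algebraically independent over $\CC$.

Say that a pair $(k,x)$ of power series in $L[[t]]$ has \newword{type} $(\xi,\eta)$ if $\xi$ and $\eta$ are elements of $L$ that are linearly independent over $\CC(z)$, and
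\[x=\xi t+O(t^2),\qquad1+k^2=\xi\eta t^2+O(t^3).\]
The initial pair $(k_i,x_i)$ has type $(\xi_i,\eta_i)$.

Suppose $(k,x)$ has type $(\xi,\eta)$.
Then $x'=(1+k^2)/x=\eta t+O(t^2)$, so $(k,x')$ has type $(\eta,\xi)$.
Since $k$ is a unit, $k^*=(1+zx^2+x^4)/k$ is a power series, and
\[1+(k^*)^2=\frac{k^2+(1+zx^2+x^4)^2}{k^2}=\xi(-\eta-2z\xi)\,t^2+O(t^3).\]
Thus $(k^*,x)$ has type $(\xi,-\eta-2z\xi)$.

By induction, the pair $(k_i,x_i)$ in every standard seed has a type.
In particular, $k_i$ is a power series with constant term $\pm\sqrt{-1}$, and $x_i$ is a power series with constant term $0$.
So every element of degree zero in $\CC A$ maps to a power series whose constant term is in $\CC$.
The element $z$ has degree zero and does not have this property.
\end{proof}

\section{Nonexistence of positive bases}\label{basis sec}
In this section, we complete the proofs of the results stated in the introduction.
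We write $k_i^*$ and $x_i'$ for the cluster variables obtained from the initial seed by the $k_i$-move and the $x_i$-move.

\subsection{A relation with no positive refinement}\label{relation sec}
Define elements of $A$ by
\[T_i=k_i^*k_i(x_i')^2,\qquad R_i=(1+x_i^4)(x_i')^2.\]
By~\eqref{moves},
\begin{equation}\label{T expand}
T_i=z(1+k_i^2)^2+R_i,\qquad R_i=(x_i^2+x_i^{-2})(1+k_i^2)^2.
\end{equation}
Eliminating $z$, we obtain
\begin{equation}\label{relation}
T_1(1+k_2^2)^2+R_2(1+k_1^2)^2=T_2(1+k_1^2)^2+R_1(1+k_2^2)^2.
\end{equation}
Expand the factors $(1+k_i^2)^2$ and $1+x_i^4$.
Then each side of~\eqref{relation} becomes a sum of products of cluster variables, which we call its \newword{terms}.
The terms on the left are $T_1$, $k_2^2T_1$ (twice), $k_2^4T_1$, and terms that do not involve $p$ or $q$.
The terms on the right are described symmetrically.

The \newword{support} of a Laurent polynomial in the initial variables is the set of monomials that appear in it with nonzero coefficient.

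\begin{lemma}\label{supports}
The only terms of~\eqref{relation} with $p/q$ in their support are $T_1$ on the left and $T_2$ on the right.
No nonzero element of $\RR A$ has its support contained in the supports of both $T_1$ and $T_2$.
\end{lemma}

\begin{proof}
The first assertion is clear from~\eqref{T expand}.
The same formula shows that the supports of $T_1$ and $T_2$ have exactly three monomials in common, namely the monomials of $z$.
Suppose that
\[u=c_1\frac pq+c_2\frac qp+c_3\frac r{pq}\]
is in $\RR A$.
Then $u$ has degree zero, so $u\in K$ by Theorem~\ref{missing}.

Consider two automorphisms of the field of rational functions in the initial variables.
The first exchanges $p$ and $q$, and the second sends $p$ to $(q^2+r)/p$.
Each fixes the remaining variables and fixes $z$, so each fixes $u$.
The first gives $c_1=c_2$.
For the second, compare the coefficients of $p^{-1}$ to get $c_1(q^2+r)=c_2q^2+c_3r$.
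Thus $u=c_1z$, and Theorem~\ref{missing} says that $c_1=0$.
\end{proof}

\subsection{Geometric coefficients}\label{coef sec}
We now prove a statement that is somewhat stronger than the classical part of Theorem~\ref{main}.

\begin{theorem}\label{no basis}
Let $\A$ be a cluster algebra of geometric type with mutable quiver $Q_n$ and with its frozen variables inverted.
Let $\A'$ be a subring of $\A$ that contains the variables of the initial seed and the four cluster variables $k_1^*,k_2^*,x_1',x_2'$.
Then $\RR\A'$ has no basis with nonnegative structure constants that contains these four variables and all monomials in the variables of the initial seed.
\end{theorem}

We first lift the relation~\eqref{relation} to $\A$.

\begin{lemma}\label{lift}
There is an equality in $\A$ between two sums that specializes, term by term, to~\eqref{relation}.
Each of its terms is a product of variables of the initial seed and variables among $k_1^*,k_2^*,x_1',x_2'$.
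\end{lemma}

\begin{proof}
Write $k$ and $x$ for $k_i$ and $x_i$.
With principal coefficients, there is a frozen vertex $y_j$ with an arrow $y_j\to j$ for each mutable vertex $j$.
The three exchange relations of the $k$-move are then
\[k\bar p=y_kq+px^2,\qquad p\bar q=y_py_k\frac rk+q\bar p,\qquad q\bar k=y_py_qy_k\bar p+\bar qx^2.\]
Solving them gives $k\bar k=x^4+y_kz_yx^2+y_py_qy_k^2$, where
\[z_y=\frac{q^2+y_pr+y_py_qp^2}{pq}\]
does not depend on $i$.

For general geometric coefficients, each $y_j$ is a Laurent monomial in the frozen variables.
The separation formula \cite[Theorem~3.7]{ca4} gives
\begin{equation}\label{with coefs}
k_ik_i^*=\pi_i\,(x_i^4+y_{k_i}z_yx_i^2+y_py_qy_{k_i}^2),\qquad x_ix_i'=\pi_i'\,(1+y_{x_i}k_i^2),
\end{equation}
where $\pi_i$ and $\pi_i'$ are also frozen Laurent monomials.
Set
\begin{gather*}
\tilde T_i=k_i^*k_i(x_i')^2,\qquad \tilde R_i=\pi_i(x_i^4+y_py_qy_{k_i}^2)(x_i')^2,\\
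S_i=\pi_iy_{k_i}(\pi_i')^2(1+y_{x_i}k_i^2)^2.
\end{gather*}
Then $\tilde T_i=z_yS_i+\tilde R_i$, and therefore
\begin{equation}\label{lifted}
\tilde T_1S_2+\tilde R_2S_1=\tilde T_2S_1+\tilde R_1S_2.
\end{equation}
Expand $S_i$ and $\tilde R_i$ into terms, and multiply by a frozen monomial to clear denominators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{no basis}]
Suppose that $\B$ is such a basis.
We first show that each $u\in\B$ has nonnegative coefficients as a Laurent polynomial in the initial seed.
Choose a monomial $M$ in the variables of that seed such that $Mu$ is a polynomial.
Since all monomials in these variables belong to $\B$, this polynomial is the expansion of $Mu$ in $\B$.
Its coefficients are structure constants, so they are nonnegative.
It follows that the specialization $\bar u$ of $u$ is an element of $\RR A$ with nonnegative Laurent coefficients.

Each term of the equality in Lemma~\ref{lift} is a product of elements of $\B$, so it is a nonnegative combination of elements of $\B$.
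If $u$ occurs in the expansion of a term, then the support of $\bar u$ is contained in the support of the specialization of that term, because no cancellation can take place.

Consider the term on the left that specializes to $T_1$.
Since $p/q$ is in the support of $T_1$, some $u\in\B$ occurs in this term and has $p/q$ in the support of $\bar u$.
The coefficient of $u$ in the whole left side is positive, so $u$ also occurs in some term on the right.
That term specializes to $T_2$, by the first assertion of Lemma~\ref{supports}.
Thus $\bar u$ is a nonzero element of $\RR A$ whose support is contained in the supports of both $T_1$ and $T_2$.
This contradicts the second assertion of Lemma~\ref{supports}.
\end{proof}

Taking $\A'$ to be $\A$, or the subring in which the frozen variables are not inverted, we obtain the classical part of Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{loc acyclic}]
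Freeze the vertex $s_1$ of $Q_7$ and do not invert it.
No move mutates at $s_1$, so the resulting cluster algebra is a subring of $A$ to which Theorem~\ref{no basis} applies.

In the mutable quiver, $x_1$ and $x_2$ are sinks.
Thus $(k_1,x_1)$ and $(k_2,x_2)$ are covering pairs in the sense of~\cite{Muller1}.
Remove one vertex from each pair.
Apart from isolated vertices, what remains is $p\dto q$ together with at most two paths $q\to k_i\to p$.
This quiver becomes acyclic after mutating at the remaining vertices $k_i$.
By the Banff algorithm of~\cite{Muller1}, the mutable quiver is locally acyclic.
\end{proof}

\subsection{Quantum cluster algebras}\label{quantum sec}
We use the standard setup of~\cite{BZ}.
The normalized monomials of the initial quantum torus satisfy $X^aX^b=v^{\Lambda(a,b)}X^{a+b}$.
Let $\mathbf b_j$ be the column of the extended exchange matrix indexed by a mutable vertex $j$.
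Compatibility says that $\Lambda(\mathbf b_j,a)$ is a fixed positive multiple of the coordinate $a_j$.

\begin{theorem}\label{no quantum basis}
No quantum cluster algebra with mutable quiver $Q_n$ has a positive basis.
\end{theorem}

\begin{proof}
It is enough to lift~\eqref{lifted}.
The coefficients of quantum cluster variables are bar-invariant~\cite{BZ}, and for quivers they are in $\ZZ_{\ge0}[v^{\pm1}]$ by Davison's theorem~\cite{Davison}.
By~\eqref{with coefs}, the classical variable $k_i^*$ is a sum of five distinct monomials, each with coefficient $1$.
Thus the quantum variable $k_i^*$ is the sum of the corresponding five normalized monomials.

Let $z_v$ be the sum of the three normalized monomials that correspond to $z_y$.
Their exponents are $h$, $h+\mathbf b_p$ and $h+\mathbf b_p+\mathbf b_q$, where $h$ is the exponent of $q/p$.
If $a_p=a_q=0$, then $\Lambda(\,\cdot\,,a)$ takes the same value on all three exponents.
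So the three middle monomials of $k_i^*$ add up to a power of $v$ times $z_vX^a$, where $X^a$ is $x_i^2k_i^{-1}$ times a frozen Laurent monomial, normalized.

Write $Y_i=X^{\mathbf b_{x_i}}$.
Multiplying $k_i^*$ on the right by $k_i(x_i')^2$, we obtain
\[\tilde T_i=z_vS_i+\tilde R_i.\]
Here $\tilde R_i$ is the sum of $x_i^4(x_i')^2$ and $(x_i')^2$, each multiplied by a frozen Laurent monomial and a power of $v$.
The element $S_i$ is a frozen Laurent monomial times a power of $v$ times a product of two factors of the form $1+v^{\ell}Y_i$.

The elements $Y_1$ and $Y_2$ commute with each other and with the frozen variables.
Therefore $S_1S_2=v^{e}S_2S_1$ for some integer $e$, and
\[\tilde T_1S_2+v^e\tilde R_2S_1=v^e\tilde T_2S_1+\tilde R_1S_2.\]
After multiplying by a frozen monomial, each side is a sum of products of quantum cluster variables, frozen variables and powers of $v$.
Setting $v$ and the frozen variables equal to $1$ gives~\eqref{relation} term by term.

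If $\B$ is a positive basis, then $\{v^ju:j\in\ZZ,\ u\in\B\}$ is a $\ZZ$-basis with nonnegative structure constants.
The proof of Theorem~\ref{no basis} now applies to this basis, with specialization also setting $v=1$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Summary of terminology}\label{summary sec}
The following table collects the terms introduced for the proof.

\begin{center}
\begin{tabular}{|p{90pt}|p{200pt}|c|}\hline
Term&Meaning&Section\\\hline
\newword{specialization}&setting the frozen variables equal to $1$&\ref{ca sec}\\\hline
\newword{positive basis}&a basis with nonnegative structure constants that contains the cluster monomials&\ref{conj sec}\\\hline
\newword{inner}, \newword{outer}&the two ways in which a vertex may be attached to $p$, $q$ and $k$&\ref{standard sec}\\\hline
\newword{$k_i$-move}&mutation at $k_i$, then $p$, then $q$&\ref{standard sec}\\\hline
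\newword{$x_i$-move}&mutation at $x_i$&\ref{standard sec}\\\hline
\newword{standard seed}&a seed reached from the initial seed by moves&\ref{standard sec}\\\hline
\newword{cyclic}&$k_i$, $x_i$ and $\star$ form an oriented triangle&\ref{class sec}\\\hline
\newword{type}&the leading coefficients attached to a pair $(k,x)$ of power series&\ref{missing sec}\\\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{AIR} T.~Adachi, O.~Iyama and I.~Reiten, \emph{$\tau$-tilting theory}, Compos. Math. \textbf{150} (2014).
\bibitem{ca3} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. \textbf{126} (2005).
\bibitem{BZ} A.~Berenstein and A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005).
\bibitem{Bi} Y.~Bi, \emph{Monoidal categorification and quantization of braid varieties}, arXiv:2609.02962.
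\bibitem{BMS} E.~Bucher, J.~Machacek and M.~Shapiro, \emph{Upper cluster algebras and choice of ground ring}, Sci. China Math. \textbf{62} (2019).
\bibitem{CL} P.~Cao and F.~Li, \emph{The enough $g$-pairs property and denominator vectors of cluster algebras}, Math. Ann. \textbf{377} (2020).
\bibitem{CGSS} M.~Castronovo, M.~Gorsky, J.~Simental and D.~E Speyer, \emph{Cluster deep loci and mirror symmetry}, arXiv:2402.16970.
\bibitem{CS} L.~Chekhov and M.~Shapiro, \emph{Teichm\"uller spaces of Riemann surfaces with orbifold points of arbitrary order and cluster variables}, Int. Math. Res. Not. (2014).
\bibitem{Davison} B.~Davison, \emph{Positivity for quantum cluster algebras}, Ann. of Math. \textbf{187} (2018).
\bibitem{DM} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021).
\bibitem{QP1} H.~Derksen, J.~Weyman and A.~Zelevinsky, \emph{Quivers with potentials and their representations I: Mutations}, Selecta Math. \textbf{14} (2008).
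\bibitem{QP2} H.~Derksen, J.~Weyman and A.~Zelevinsky, \emph{Quivers with potentials and their representations II: Applications to cluster algebras}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem{Fomin} S.~Fomin, \emph{Total positivity and cluster algebras}, Proceedings of the International Congress of Mathematicians, Hyderabad, 2010, Vol.~II.
\bibitem{ca1} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem{ca4} S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras IV: Coefficients}, Compos. Math. \textbf{143} (2007).
\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).
\bibitem{HL} D.~Hernandez and B.~Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010).
\bibitem{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.~Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).
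\bibitem{KQ} Y.~Kimura and F.~Qin, \emph{Graded quiver varieties, quantum cluster algebras and dual canonical basis}, Adv. Math. \textbf{262} (2014).
\bibitem{LS} K.~Lee and R.~Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. \textbf{182} (2015).
\bibitem{Liu} T.~Liu, \emph{Categorified cluster structures on Coulomb branches of certain star-shaped quivers}, arXiv:2610.11427.
\bibitem{Muller1} G.~Muller, \emph{Locally acyclic cluster algebras}, Adv. Math. \textbf{233} (2013).
\bibitem{Muller2} G.~Muller, \emph{The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. \textbf{23} (2016).
\bibitem{Plamondon} P.-G.~Plamondon, \emph{Cluster algebras via cluster categories with infinite-dimensional morphism spaces}, Compos. Math. \textbf{147} (2011).
\bibitem{framework} N.~Reading and D.~E Speyer, \emph{Combinatorial frameworks for cluster algebras}, arXiv:1111.2652.
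\bibitem{RStella} N.~Reading and S.~Stella, \emph{Theta functions in acyclic affine type}, arXiv:2603.23429.
\bibitem{SZ} P.~Sherman and A.~Zelevinsky, \emph{Positivity and canonical bases in rank $2$ cluster algebras of finite and affine types}, Mosc. Math. J. \textbf{4} (2004).
\end{thebibliography}

\end{document}
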